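\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
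\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.} }

\begin{document}

\begin{center}
{\LARGE\bf Ritt's theorem on Poincar\'e functions\\[2mm]
in several variables}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.8\linewidth}
{\bf Abstract}\\
In 1926 Ritt showed that the Poincar\'e function of a rational map
satisfies an algebraic differential equation only for power maps,
Chebyshev maps and Latt\`es maps. We solve the corresponding problem
for holomorphic endomorphisms of $\PP^k$, for every $k$. A Poincar\'e
map of $f$ is differentially algebraic if and only if $f$ is the
quotient of an affine map of $\C^k$ by a discrete affine group. The
same maps are characterized by having a finite-dimensional Malgrange
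groupoid, and by preserving a rational geometric structure of finite
type. We also show that if $f$ is not postcritically finite and
preserves no algebraic multi-distribution, then its Poincar\'e maps
satisfy no algebraic partial differential equation at all.
\end{minipage}
}

\section{Introduction}

Throughout, $f$ is a holomorphic endomorphism of $X=\PP^k$ of algebraic
degree $d\geq 2$. We are concerned with the differential equations
satisfied by the following transcendental maps.

\begin{definition}
Let $a$ be a repelling periodic point of period $q$, with multipliers
$\lambda_1,\dots,\lambda_k$, and put $S=\diag(\lambda_1,\dots,\lambda_k)$.
The germs of biholomorphisms of $(\C^k,0)$ which commute with $S$ form
a linear algebraic group $C(S)$ of polynomial automorphisms.
A {\bf Poincar\'e map} at $a$ is a holomorphic map $\sigma:\C^k\to X$,
locally invertible at $0$, such that
\[
\sigma(0)=a,\qquad f^q\circ\sigma=\sigma\circ N,
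\]
where $N\in C(S)$ has semisimple part $S$.
\end{definition}

Such a map always exists, by the Poincar\'e--Dulac theorem.
For $k=1$ it is the classical Poincar\'e function.

\begin{definition}
Let $\sigma_1,\dots,\sigma_k$ be affine coordinates of $\sigma$. The map
$\sigma$ is {\bf differentially algebraic} if the $\sigma_i$ and all
their partial derivatives generate a field of finite transcendence
degree over $\C(z_1,\dots,z_k)$. It is {\bf hypertranscendental} if the
$\sigma_i$ and all their partial derivatives are algebraically
independent over $\C(z_1,\dots,z_k)$.
\end{definition}

The first condition says that each $\sigma_i$ satisfies an algebraic
ordinary differential equation in each variable separately. For $k=1$
exactly one of the two conditions holds, and it is known which one.

\begin{theorem}[\cite{Ritt}]
Let $k=1$. A Poincar\'e function of $f$ is differentially algebraic if
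and only if $f$ is conjugate to $z^{\pm d}$, to a Chebyshev polynomial
up to sign, or to a Latt\`es map.\hfill$\blacksquare$
\end{theorem}

In several variables, the role of Ritt's three families is played by
the following class.

\begin{definition}\label{def:int}
The map $f$ is {\bf integrable} if there are a holomorphic map
$\sigma:\C^k\to X$ with discrete fibres, a group $\Gamma$ of affine
transformations of $\C^k$, and an affine map $A$, such that the image of
$\sigma$ contains a non-empty Zariski open set, the fibres of $\sigma$
are the $\Gamma$-orbits, and $f\circ\sigma=\sigma\circ A$.
\end{definition}

Here is the earlier work closest to our problem.

(1) Still for $k=1$, Becker and Bergweiler \cite{BB} treated the other
conjugacies of local dynamics. Buium and Zimmerman \cite{BZ} and Casale
\cite{Cas1} recovered Ritt's list from differential invariants. Casale
showed that it is the list of maps whose Malgrange groupoid \cite{Mal}
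is finite-dimensional.

(2) Dinh and Sibony \cite{DS1} proved that two commuting endomorphisms
of $\PP^k$ with multiplicatively independent degrees are integrable.

(3) Latt\`es maps, which are the integrable maps with $\Gamma$
crystallographic, were characterized through their Green current by
Berteloot and Loeb \cite{BL}.

(4) For $k=2$, Favre and Pereira \cite{FP} classified the endomorphisms
which preserve a web.

As far as we know, Ritt's theorem has not been extended to any
$k\geq2$. We prove that a Poincar\'e map is differentially algebraic
exactly when $f$ is integrable (Theorem \ref{equiv}); the main step is
Theorem \ref{main}. For $k\geq 2$ a map may be neither differentially
algebraic nor hypertranscendental. Theorem \ref{hyper} confines this
behaviour to two special classes.

Let us collect the tools. Denote by $\omega$ the Fubini--Study form.

\begin{theorem}[see \cite{DS2}]\label{green}
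\ \begin{itemize}
\item[(a)] There is a positive closed current $T=\omega+dd^cv$, with $v$
continuous, such that $f^*T=d\cdot T$. The probability measure $\mu=T^k$
is invariant and ergodic, and gives no mass to pluripolar sets. Its
support is denoted by $\J$.
\item[(b)] The repelling periodic points lying in $\J$ are dense in $\J$.
\item[(c)] There is a proper algebraic subset $\E\subset X$ such that
$d^{-kn}(f^n)^*\delta_x\to\mu$ for every $x\notin\E$.
\hfill$\blacksquare$
\end{itemize}
\end{theorem}

\begin{remark}\label{basic}
A Poincar\'e map is injective on a small ball $B$ about $0$, and equals
$f^{qn}\circ\sigma\circ N^{-n}$ on $N^n(B)$. These sets exhaust $\C^k$.
Hence $\sigma$ is open and has discrete fibres, and its critical values
lie in a countable union of algebraic hypersurfaces. If $a\in\J$, the
image of $\sigma$ contains $X\setminus\E$, by (c).
\end{remark}

Let $F_r\to X$ be the bundle of $r$-frames, that is, of $r$-jets of
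local biholomorphisms $(\C^k,0)\to X$. It is a principal bundle under the
jet group $\Diff_r$. A local biholomorphism $h$ lifts to a map $h_r$ of
frames commuting with $\Diff_r$, and a local vector field $\xi$ lifts to
a field $\xi_r$. For a frame $e$ at $x$, the map $\xi\mapsto\xi_r(e)$
identifies $J^r_xTX$ with $T_eF_r$.

\begin{definition}
Let $\I_r$ be the field of rational functions on $F_r$ invariant under
$f_r$. Its elements are the {\bf differential invariants} of order $r$.
Put $n_r=\dim F_r-\operatorname{trdeg}\I_r$. We say that $f$ has
{\bf finite type} if the sequence $n_r$ is bounded. A {\bf symmetry} is
a local holomorphic vector field $\xi$ with $\xi_r\Phi=0$ for all $r$
and all $\Phi\in\I_r$.
\end{definition}

The Malgrange groupoid of $f$ is the groupoid preserving the
differential invariants \cite{Cas2}, so finite type means that it is
finite-dimensional. By Theorem \ref{green}(a), $\I_0=\C$ and $n_0=k$.
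We shall apply the next result to $f_r$.

\begin{theorem}[{\cite[Theorem 4.1]{AC}}]\label{AC}
For a dominant rational self-map of a complex variety there is an
invariant dominant rational map to another variety, whose fibre through
a very general point is the Zariski closure of the orbit of that point.
\hfill$\blacksquare$
\end{theorem}

\section{Symmetries of the differential invariants}

The first three statements below belong to the standard theory of
algebraic pseudogroups (compare \cite{Cas2,Gro}). We prove them in the
form we need.

The field $\I_r$ is stable under $\Diff_r$. So the common kernel of the
differentials of its elements descends to a subbundle
$R_r\subset J^rTX$ of rank $n_r$, defined over a non-empty Zariski open
set $X_r$.

\begin{lemma}\label{orbit}
Let $x\in X$ be very general and $e$ an $r$-frame at $x$. Let $Z$ be an
algebraic bundle associated with $F_r$, and let $\pi:F_r\to Z$ be the map
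$e'\mapsto[e',\zeta_0]$ given by a point $\zeta_0$ of the typical fibre.
Then every irreducible component of the Zariski closure of the orbit of
$\pi(e)$ dominates $X$, and its dimension is the rank of $d_e\pi$ on
$R_r(x)$.
\end{lemma}

\pf By right translation, Theorem \ref{AC} applies to every frame at
$x$. Hence the closure $P$ of the orbit of $e$ is smooth over $X_r$,
with tangent bundle given by $R_r$. The orbit of $x$ stays in $X_r$ and
avoids the critical set. Therefore $f_r$ maps the germ of $P$ at each
point of the orbit isomorphically onto the germ at the next point,
compatibly with $\pi$. So $\pi|_P$ has the same rank at all these
points. They are dense in $P$, so this is the generic rank on every
component of $P$. For $Z=X$ the orbit closure is $X$, because
$\I_0=\C$. Thus every component of $P$ dominates $X$.
\epf

\begin{claim}\label{prolong}
Over a Zariski open set, the projection $R_{r+1}\to R_r$ is surjective,
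and $R_{r+1}\subset J^1R_r$ inside $J^1(J^rTX)$.
\end{claim}

\pf Surjectivity is Lemma \ref{orbit} for the projection
$F_{r+1}\to F_r$. For a function $\Phi$ on $F_r$, define its total
derivatives on $F_{r+1}$ by
\[
(\partial_i\Phi)(j^{r+1}_0\psi)
=\frac{\partial}{\partial t_i}\Big|_{t=0}\Phi\big(j^r_0\psi(t+\cdot)\big).
\]
They commute with lifts of local biholomorphisms. Thus
$\partial_i\I_r\subset\I_{r+1}$ and
$\xi_{r+1}(\partial_i\Phi)=\partial_i(\xi_r\Phi)$. If
$j^{r+1}_x\xi\in R_{r+1}$ and $\Phi\in\I_r$, it follows that $\xi_r\Phi$
vanishes to second order along the frames at $x$. This says that
$j^r\xi$ is tangent to $R_r$ at $x$.
\epf

\begin{proposition}\label{killing}
Let $f$ have finite type. Over a non-empty Zariski open set $X^\circ$,
the symmetries form a locally constant sheaf of Lie algebras of finite
dimension $n$, spanning $TX$. At every point of $X$, the germs of
symmetries form a space of dimension at most $n$.
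\end{proposition}

\pf The sequence $n_r$ is non-decreasing, hence equal to some $n$ for
large $r$. For such $r$, the maps $R_{r+2}\to R_{r+1}\to R_r$ are
generically isomorphisms. Then $R_{r+1}\subset J^1R_r$ is a connection
on $R_r$. Since $R_{r+2}\subset J^1R_{r+1}$, every vector of $R_r$ is the
value of a section whose covariant derivative vanishes to second order
at that point. So the connection is flat.

A horizontal section has its $1$-jet in $J^{r+1}TX$, hence has the form
$j^r\xi$. The horizontal sections are therefore the fields $\xi$ with
$j^{r+1}\xi\in R_{r+1}$. These sheaves decrease with $r$ and all have
rank $n$, so by analytic continuation they are the sheaf of symmetries.
They span $TX$ because $R_r\to R_0=TX$ is onto. For the last assertion,
restrict germs to a nearby ball in $X^\circ$.
\epf

We now relate the invariants to the Poincar\'e maps.

\begin{proposition}\label{estimate}
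Let $\sigma$ be a Poincar\'e map. If $\sigma$ is differentially
algebraic, then $f$ has finite type. If $\sigma$ is not
hypertranscendental, then $\I_r\neq\C$ for some $r$.
\end{proposition}

\pf Let $\mathcal S_r\subset J^r(\C^k,X)$ be the Zariski closure of the
set of jets $j^r_z\sigma$, and let $s_r=\dim\mathcal S_r$. Take a very
general frame $e=j^r_0(\sigma\circ\psi)$, with $\psi(0)$ close to $0$.
Its image under $f_r^{qm}$ is $j^r_0(\sigma\circ N^m\circ\psi)$. This is
the composition of an element of $\mathcal S_r$ with
$j^r_0(h\circ\psi)$, where $h=N^m\in C(S)$. By Theorem \ref{AC},
\[
n_r\leq s_r+\dim C(S).
\]
If $\sigma$ is differentially algebraic, $s_r$ is bounded, and so is
$n_r$.

Suppose that $\sigma$ is not hypertranscendental. Order the derivatives
of the $\sigma_i$ by total order and then lexicographically. One of them
is algebraic over $\C(z)$ and the preceding ones. Differentiating its
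minimal polynomial, we see that the same is true of all its derivatives.
Hence the codimension $\dim F_r+k-s_r$ of $\mathcal S_r$ tends to
infinity, and $n_r<\dim F_r$ for large $r$.
\epf

The next lemma passes from $N$ to its semisimple part by working on
finite jets. Ornea and Verbitsky use this argument for ideals invariant
under a linear contraction \cite[Theorem 2.1]{OV}.

\begin{lemma}\label{hull}
Let $\sigma$ be a Poincar\'e map and $H$ the Zariski closure of
$\langle N\rangle$ in $C(S)$. Then $H$ preserves $\Phi\circ\sigma_r$ for
every $\Phi\in\I_r$. Moreover, $H$ contains a one-parameter group
$t^E=\diag(t^{w_1},\dots,t^{w_k})$ with positive integers $w_i$.
\end{lemma}

\pf Write $\Phi\circ\sigma_r=P/Q$, where $P$ and $Q$ are power series in
$z$ with coefficients in $\C[\Diff_r]$. Modulo any power of the ideal
$(z)$, the identity $(P\circ h_r)\,Q=P\,(Q\circ h_r)$ is a Zariski closed
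condition on $h\in C(S)$. It holds for the powers of $N$, hence on $H$.

By the Jordan--Chevalley decomposition, $S\in H$. So $H$ contains $t^E$
as soon as $\langle w,\alpha\rangle=0$ for all $\alpha\in\Z^k$ with
$\lambda^\alpha=1$. This rational linear system has the positive
solution $(\log|\lambda_i|)$, hence also a positive integer solution.
\epf

We write $E=\sum w_iz_i\partial/\partial z_i$ for the generator of $t^E$.

\section{Uniformizing an endomorphism of finite type by an affine group}

\begin{theorem}\label{main}
An endomorphism $f$ of finite type is integrable. Moreover, the map
$\sigma$ of Definition \ref{def:int} can be chosen so that
$\sigma^{-1}(\J)$ is an orbit of a group of affine maps which is
nilpotent of class at most two.
\end{theorem}

\pf We take a Poincar\'e map at a point where the symmetries are regular.
In Steps 1--4 we show that its local deck transformations extend, first
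to birational maps and then to polynomial automorphisms. In Steps 5--8
we show that they are affine. That second half studies the group
preserving the pull-back of $T$, an idea used in \cite{BL,DS1}.

\step{1} Choose a repelling periodic point
$a\in(\J\cap X^\circ)\setminus\E$ and a Poincar\'e map $\sigma$ at $a$.
Let $\g$ be the Lie algebra of germs of symmetries at $a$, transported
to $0\in\C^k$ by $\sigma$. It has dimension $n$ and spans $T_0\C^k$. By
Lemma \ref{hull}, $H$ normalizes $\g$, and $E\in\g$.

The operator $\operatorname{ad}E$ is diagonal on monomial vector fields,
with finite-dimensional eigenspaces. Since $\g$ is finite-dimensional
and stable under this operator, $\g$ is graded and consists of
polynomial fields. The fields of negative degree in $\g$ generate a
unipotent group of polynomial automorphisms. The orbit of $0$ under this
group is open and $t^E$-invariant, so it is the whole of $\C^k$.

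By analytic continuation, the elements of $\g$ annihilate all the
functions $\Phi\circ\sigma_r$ everywhere. By the last assertion of
Proposition \ref{killing}, they account for all germs of symmetries at
each non-critical point of $\sigma$. Consequently, a local
biholomorphism $h$ between non-critical points, with
$\sigma\circ h=f^m\circ\sigma$ for some $m\geq0$, satisfies $h_*\g=\g$.

\step{2} Let $\iota$ be the map from $\C^k$ to the Grassmannian of $\g$
which sends $z$ to the subalgebra of fields vanishing at $z$. It is
equivariant for the transitive unipotent group of Step 1. We have
$E\in\iota(z)$ only for $z=0$, so $\iota$ is injective. Hence $\iota$
identifies $\C^k$ with a Zariski open subset of
$Y:=\overline{\iota(\C^k)}$.

Let $G_1\subset\Aut(\g)$ be the stabilizer of $Y$. It is a linear
algebraic group, and its orbit $G_1\cdot0$ is a smooth open subset of
$Y$ containing $\C^k$. For $h$ as at the end of Step 1 we have
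$\iota\circ h=h_*\circ\iota$. So $h$ is the restriction of an element of
$G_1$.

Let $\Sigma$ be the semigroup of all $h\in G_1$ such that
$\sigma\circ h=f^m\circ\sigma$ on $\C^k\cap h^{-1}(\C^k)$, for some
$m\geq0$. Let $\Gamma\subset\Sigma$ be the group corresponding to $m=0$.
Then $N\in\Sigma$. By Remark \ref{basic}, $f$ has a local lift, so
$\Sigma$ contains an element $A$ with $m=1$. Also, any two non-critical
points in one fibre of $\sigma$ lie in one $\Gamma$-orbit.

\step{3} Put $\Omega=\Sigma\cdot\C^k$, a Zariski open subset of
$G_1\cdot0$. The maps $f^m\circ\sigma\circ h^{-1}$ on the sets $h(\C^k)$
glue to a holomorphic extension $\sigma:\Omega\to X$ with discrete
fibres. For $h\in\Sigma$ we have $h\Omega\subset\Omega$. The increasing
chain of open sets $h^{-j}\Omega$ stabilizes, so $h\Omega=\Omega$. Hence
$\Omega$ is invariant under the Zariski closure $G$ of the group
generated by $\Sigma$. Note that $G$ contains the image of $t^E$.

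Let $z,z'\in\C^k$ have the same image $x$, and let $B'$ be a small ball
about $x$. The components $W\ni z$ and $W'\ni z'$ of
$\sigma^{-1}(B')\subset\Omega$ lie in $\C^k$, map onto $B'$, and contain
no other point above $x$. Using a regular value in $B'$, we find
$\gamma\in\Gamma$ with $\gamma W\cap W'\neq\emptyset$. Then
$\gamma W=W'$, so $\gamma z=z'$. Thus $\Gamma$ is transitive on each
fibre in $\C^k$.

In particular, $f^{qm}(\sigma(z))=a$ implies $z\in N^{-m}\Gamma\cdot0$.
Since $a\notin\E$ and $\sigma$ is open, Theorem \ref{green}(c) gives
\begin{equation}\label{dense}
\C^k\cap\sigma^{-1}(\J)\ \subset\
\overline{\textstyle\bigcup_{m\geq0}N^{-m}\Gamma\cdot0}.
\end{equation}
The left-hand side is not pluripolar. So $G\cdot0$ is Zariski dense,
hence open. Being $N$-invariant, it contains $\C^k$. Therefore
$\Omega=G\cdot0=G^0\cdot0$.

\step{4} We prove that $\Omega=\C^k$. First, $\Omega$ contains no compact
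curve $C$. Indeed, $\int_C\sigma^*\omega$ would be positive, because the
fibres of $\sigma$ are discrete. Take $m\geq1$ with $N^m\in G^0$. Then
$N^mC$ is homologous to $C$ in $\Omega$, whereas
\[
\int_{N^mC}\sigma^*\omega=d^{qm}\int_C\sigma^*\omega .
\]

Now write $G^0=R\rtimes L$, with $R$ unipotent and $L$ reductive,
containing $t^E$. All weights of $t^E$ on $T_0\Omega$ are positive. So
the Lie algebra of the stabilizer of $0$ in $L$ contains all weight
spaces of non-positive weight, and these form a parabolic subalgebra.
The orbit $L\cdot0$ is thus projective, and hence is a point. It follows
that $\Omega=R\cdot0$ is an affine space of dimension $k$. An injective
polynomial self-map of $\C^k$ is surjective, so $\Omega=\C^k$.

We replace $G$ by its image in $\Aut(\C^k)$. It is an algebraic group of
polynomial automorphisms of bounded degree. It remains to find
coordinates in which all elements of $\Sigma$ are affine.

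\step{5} Put $\delta=d^q$ and $\tau=\sigma^*T$. Then $\tau=dd^cu$ with
$u$ continuous, $N^*\tau=\delta\tau$, and $\tau^k$ has support
$\sigma^{-1}(\J)$. Observe that
\begin{equation}\label{nonzero}
\phi^*\tau\neq0\quad\text{for every non-constant holomorphic }
\phi:\C\to\C^k .
\end{equation}
Otherwise $-v\circ\sigma\circ\phi$ would be a bounded subharmonic
function on $\C$ with non-zero Laplacian $(\sigma\circ\phi)^*\omega$.

Let $\A=\{h\in G: h^*\tau=\tau\}$. This is a closed subgroup of $G$,
normalized by $N$ and containing $\Gamma$. We claim that the map
$\A\to\C^k$, $h\mapsto h(0)$, is proper. Let $h_j\in\A$, with $h_j(0)$
bounded. Define $\rho_j$ by $\max_{|z|\leq\rho_j}|h_j(z)-h_j(0)|=1$. If
$\rho_j\to0$ along a subsequence, the maps $h_j(\rho_jz)$ subconverge to
a non-constant polynomial map $\phi$, with
\[
\phi^*\tau=\lim dd^c\big(u(\rho_jz)\big)=0 .
\]
This contradicts \eqref{nonzero}. So the $h_j$ subconverge to a
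polynomial map $h$ with $h^*\tau=\tau$. As $\tau^k\neq0$, the map $h$ is
dominant. Embed $G$ as a closed subgroup of $GL(\mathcal V)$, where
$\mathcal V$ is a finite-dimensional invariant space of polynomials
containing the coordinates. The operator $h^*$ is injective on
$\mathcal V$, so the convergence takes place in $G$. The claim follows.

Thus the stabilizer $K\subset\A$ of $0$ is compact, and the orbit
$\A\cdot0$ is closed. Since $0$ lies in the support of $\tau^k$,
\eqref{dense} gives $\A\cdot0=\sigma^{-1}(\J)$.

\step{6} Write $N=N_hN_eN_u$, a product of commuting factors, with
$N_h=\diag|\lambda_i|$, $N_e$ diagonal unitary, and $N_u$ unipotent.
Give $z_i$ the weight $s_i>0$ defined by $|\lambda_i|=\delta^{s_i}$.
Under $h\mapsto N_h^{-m}hN_h^m$, the monomial $z^\alpha$ in the $i$-th
component of $h$ is multiplied by $\delta^{m\kappa}$, where
$\kappa=\sum_j\alpha_js_j-s_i$. We call this term raising, neutral or
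lowering when $\kappa$ is positive, zero or negative.

The coefficients of $(N_eN_u)^{\pm m}$ grow at most polynomially. So if
$N^{-m}hN^m$ is bounded for $m\geq0$, then $h$ has no raising terms. If
it is bounded for all $m\in\Z$, then $h$ commutes with $N_h$.

Let $h\in\A$. Since $N^{-m}h(0)\to0$, Step 5 shows that $N^{-m}hN^m$ is
bounded for $m\geq0$. Let $h_0$ be the neutral part of $h$. Then
\[
N^{-m}hN^m=N_e^{-m}\,(N_u^{-m}h_0N_u^m)\,N_e^m+o(1).
\]
The bracket is bounded and polynomial in $m$, so it equals $h_0$. Letting
$m\to\infty$ with $N_e^m\to\operatorname{id}$, we get $h_0\in K$.

Let $U$ be the unipotent algebraic group of maps of the form
``identity plus lowering terms'', and put $\N=\A\cap U$. We have shown
that $\A=\N K$. Conjugation by $N^{-1}$ is an automorphism of the Lie
group $\N$ which contracts it to the identity, so $\N$ is connected. The
group $\N\cap K$ is compact and unipotent, hence trivial. Therefore
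$h\mapsto h(0)$ identifies $\N$ with $\sigma^{-1}(\J)$, and $\tau^k$ with
a Haar measure. As $N^*\tau^k=\delta^k\tau^k$, the real Lie algebra $\n$
of $\N$ satisfies
\begin{equation}\label{det}
\big|\det(N_*|_\n)\big|=\delta^k .
\end{equation}

\step{7} We prove that every $s_i$ equals $\frac12$ or $1$. Decompose
$\n=\bigoplus\n_s$, where the eigenvalues of $N_*$ on $\n_s$ have modulus
$\delta^s$. Let $V_s\subset\C^k$ be the coordinate subspace of weight
$s$. Evaluation at $0$ is injective on $\n$, and maps $\n_s$ onto a real
subspace $W_s\subset V_s$. The Zariski closure of $\N$ has Lie algebra
$\n+i\n$, and its orbit through $0$ is dense, hence open. So
$W_s+iW_s=V_s$. By \eqref{det},
\begin{equation}\label{count}
\sum_s s\dim_\R W_s=k=\sum_s\dim_\C V_s .
\end{equation}

Let $0\neq\xi\in\n_s$, and put $\phi(t)=\exp(t\xi)(0)$ for $t\in\C$. The
measure $\nu=\phi^*\tau$ is non-zero, by \eqref{nonzero}, and invariant
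under real translations. Put $\xi_m=N^{-m}_*\xi$ and
$\rho_m=1/\|\xi_m\|$, so that $\rho_m=\delta^{sm+o(m)}$. For
$|t|\leq2\rho_m$, the points $N^{-m}\phi(t)=\exp(t\xi_m)(0)$ stay in a
fixed compact set, on which $u$ is bounded. Hence
\begin{equation}\label{mass}
\nu\{|t|\leq\rho_m\}\leq C\delta^m .
\end{equation}
The left-hand side is at least $c\rho_m$ for large $m$, with $c>0$. Thus
$s\leq1$.

Suppose that $W_s$ contains a complex line, and take $\xi,\eta\in\n_s$
with $\eta(0)=i\xi(0)\neq0$. If $[\xi,\eta]\neq0$, then $\n_{2s}\neq0$,
so $s\leq\frac12$. If $[\xi,\eta]=0$, then $\eta=i\xi$ along the curve
$\phi$. In that case $\nu$ is invariant under all translations, and
\eqref{mass} again gives $s\leq\frac12$.

If $W_s$ contains no complex line, then $\dim_\R W_s=\dim_\C V_s$. In all
cases we obtain $s\dim_\R W_s\leq\dim_\C V_s$, and \eqref{count} forces
equality. Hence $\C^k=V_{1/2}\oplus V_1$, with $W_{1/2}=V_{1/2}$ and
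$W_1$ a real form of $V_1$. In particular $\N$ has class at most two.

\step{8} Write the points of $V_{1/2}\oplus V_1$ as $(z,w)$. The elements
of $\n_1$ are constant fields. Those of $\n_{1/2}$ are the fields
$\xi_b=(b,\ell(b,z))$, $b\in V_{1/2}$, where $\ell$ is $\R$-linear in $b$
and $\C$-linear in $z$. So $\N$ consists of affine maps. Let $\ell'$ be
the part of $\ell$ which is $\C$-linear in $b$. Replacing $w$ by
$w-\frac12\ell'(z,z)$, we may assume that $\ell'(z,z)=0$.

An automorphism commuting with $N_h$ has the form
$(z,w)\mapsto(Pz,Qw+p(z))$, with $P,Q$ linear and $p$ quadratic. If it
normalizes $\n$, then
\[
\ell(Pb,Pz)=Q\,\ell(b,z)+dp_z(b).
\]
Taking the part which is $\C$-linear in $b$ and setting $b=z$, we get
$p=0$. Such an automorphism is therefore linear.

Finally, let $h\in\Sigma$. It multiplies $\tau$ by a constant, so it
preserves $\sigma^{-1}(\J)=\N\cdot0$. Write $h=h_1h_2$, with $h_1\in\N$
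and $h_2(0)=0$. For every $m\in\Z$, the element $h_2^{-1}N^{-m}h_2N^m$
preserves $\tau$ and fixes $0$, so it lies in the compact group $K$. By
Step 6, $h_2$ commutes with $N_h$. It then normalizes both $U$ and $\A$,
hence $\N$. So $h_2$ is linear and $h$ is affine. This applies to $A$
and to all elements of $\Gamma$. The condition on the image of $\sigma$
holds by Remark \ref{basic}.
\epf

\section{Differentially algebraic Poincar\'e maps come from integrable
endomorphisms}

\begin{theorem}\label{equiv}
For an endomorphism $f$ of $\PP^k$ of degree $d\geq2$, the following are
equivalent:
\begin{itemize}
\item[(i)] some Poincar\'e map of $f$ is differentially algebraic;
\item[(ii)] $f$ has finite type;
\item[(iii)] $f$ is integrable;
\item[(iv)] $f$ preserves a rational flat torsion-free affine connection;
\item[(v)] every Poincar\'e map of $f$ is differentially algebraic.
\end{itemize}
\end{theorem}

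\pf Proposition \ref{estimate} and Theorem \ref{main} give
(i)$\Rightarrow$(ii)$\Rightarrow$(iii), and Theorem \ref{green}(b) gives
(v)$\Rightarrow$(i). For (iii)$\Rightarrow$(iv) we push the standard
connection forward, and prove that it is rational by Siegel's method of
counting zeros. This takes Steps 1 and 2. Step 3 proves
(iv)$\Rightarrow$(v).

\step{1} Let $\sigma,\Gamma,A$ be as in Definition \ref{def:int}. The map
$\sigma$ is locally finite and $\Gamma$ is transitive on its fibres. So
its critical values form a proper analytic subset of its image. Outside
this subset, the standard connection of $\C^k$ descends to a flat
torsion-free connection $\nabla$, which $f$ preserves.

Choose a repelling periodic point $a\in\J\setminus\E$, of period $q$,
which is a regular value in the image of $\sigma$. For a suitable
$\gamma\in\Gamma$, the map $N=\gamma^{-1}A^q$ fixes a point above $a$.
After an affine change of coordinates, $\sigma$ is a Poincar\'e map at
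$a$, with $N$ linear. Put $\delta=d^q$.

Let $x_1,\dots,x_k$ be an affine chart containing $a$, and let $\theta$
be a Christoffel symbol of $\nabla$ in this chart. It suffices to show
that $\theta$ is algebraic over $\C(x)$. Indeed, a polynomial multiple of
$\theta$ is then integral over $\C[x]$. By Riemann's extension theorem
this multiple is an entire function of polynomial growth.

\step{2} Suppose that $\theta$ is transcendental over $\C(x)$. By
counting coefficients, for large $m$ there is a non-zero function
$\psi=P(x,\theta)$, with $P$ a polynomial of degree at most $m$, whose
order of vanishing at $a$ is $M\geq c\,m^{1+1/k}$. Below, $c$ and $C$
denote positive constants independent of $m$ and $j$.

Let $B$ be a small ball about $0$. Lift $f$ to a homogeneous map $F$ of
$\C^{k+1}$, and lift $\sigma$ near $\overline B$ to a map $\hat\sigma$
with values in $\C^{k+1}\setminus\{0\}$. Then
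$y=(y_0,\dots,y_k)=F^{qj}\circ\hat\sigma$ lifts
$\sigma^{(j)}:=\sigma\circ N^j$, and $|\log\|y\||\leq C\delta^j$ on $B$.
Let $\Delta$ be the Jacobian determinant of $(y_1/y_0,\dots,y_k/y_0)$.

The map $\sigma^{(j)}$ sends the standard connection to $\nabla$. Hence
$\Delta^2\cdot\theta\circ\sigma^{(j)}$ is a universal polynomial in the
first and second derivatives of the $y_i/y_0$. For a suitable fixed
integer $l$, the function
\[
\Psi_j=(y_0^l\Delta^2)^m\cdot\psi\circ\sigma^{(j)}
\]
is therefore holomorphic. By Cauchy's estimates,
$\log|\Psi_j|\leq Cm\delta^j$ on $\frac12B$ for large $j$.

Fix $z_*$ near $0$ with $\psi(\sigma(z_*))\neq0$. At the point
$N^{-j}z_*$, which tends to $0$, we have $|y_0|\geq e^{-C\delta^j}$ and
$|\Delta|\geq c$. So $\log|\Psi_j|\geq-Cm\delta^j$ at this point, for
large $j$. By the submean inequality, the $L^1$ norm of $\log|\Psi_j|$ on
$\frac14B$ is at most $Cm\delta^j$. The Chern--Levine--Nirenberg
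inequality \cite[Ch.~III, \S3]{Dem} now gives
\begin{equation}\label{CLN}
\int_{\frac18B}dd^c\log|\Psi_j|\wedge(dd^c\log\|y\|)^{k-1}
\leq Cm\,\delta^{kj}.
\end{equation}

Fix a ball $W$ about $a$, disjoint from $\E$, on which $\theta$ is
holomorphic near the closure. The measure
$\nu=dd^c\log|\psi|\wedge\omega^{k-1}$ on $W$ has mass at least $cM$, by
Lelong's inequality. Above $W$, the divisor of $\Psi_j$ contains the
pull-back of the divisor of $\psi$. So the left-hand side of \eqref{CLN}
is at least $c$ times the mass of $(f^{qj})^*\nu$ on $\sigma(\frac18B)$.
By Theorem \ref{green}(c) and Fatou's lemma,
\[
\liminf_j\ \delta^{-kj}\,(f^{qj})^*\nu\big(\sigma(\tfrac18B)\big)
\geq c\,M\,\mu\big(\sigma(\tfrac18B)\big).
\]
The last factor is positive, since $a\in\J$. Hence $M\leq Cm$, which is
absurd for large $m$.

\step{3} Assume (iv), and let $\sigma$ be any Poincar\'e map. The
Christoffel symbols of $\nabla$ in a $2$-frame are differential
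invariants. By Lemma \ref{hull}, $t^E$ preserves $\sigma^*\nabla$. The
Christoffel symbols of $\sigma^*\nabla$ are thus weighted homogeneous
meromorphic functions. Such a function equals the quotient of the lowest
weight parts of its numerator and denominator, so it is rational.

The transformation rule for Christoffel symbols now expresses the second
derivatives of $\sigma$ rationally in $z$, $\sigma$ and the first
derivatives of $\sigma$. So $\sigma$ is differentially algebraic.
\epf

Recall that a geometric structure has finite type if the symbols of the
prolongations of the linear equation for its infinitesimal automorphisms
eventually vanish. Examples are affine and projective connections,
conformal structures for $k\geq3$, and, for $k\geq2$, webs formed by at
least $k+1$ codimension one foliations in general position.

\begin{corollary}
An endomorphism of $\PP^k$ of degree $d\geq2$ which preserves a rational
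geometric structure of finite type is integrable.
\end{corollary}

\pf The coefficients of the structure in a frame are differential
invariants. By Claim \ref{prolong}, the bundles $R_r$ lie in the
prolongations of the equation for its infinitesimal automorphisms. These
have bounded rank, so Theorem \ref{main} applies.
\epf

\section{Poincar\'e maps are hypertranscendental outside two special
classes}

\begin{definition}
A {\bf multi-distribution} is an algebraic subset of the Grassmann
bundle of $p$-planes in $TX$, $0<p<k$, whose components all dominate $X$
and are generically finite over it. The map $f$ is {\bf postcritically
finite} if each component of its critical hypersurface has a finite
forward orbit.
\end{definition}

For $k=2$ a multi-distribution is a foliation or a web. We shall use
Cartan's classification in the following form.

\begin{theorem}[\cite{SS,GQS}]\label{cartan}
Let $\hat\g$ be an infinite-dimensional closed transitive Lie algebra of
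formal vector fields on $\C^k$, with irreducible linear isotropy. Then
either $\hat\g$ contains all formal vector fields, or it preserves a
formal volume form or a formal symplectic form, up to constant factors.
\hfill$\blacksquare$
\end{theorem}

\begin{theorem}\label{hyper}
Suppose that some Poincar\'e map of $f$ is not hypertranscendental. Then
at least one of the following holds:
\begin{itemize}
\item[(a)] $f$ preserves a multi-distribution;
\item[(b)] $f$ preserves a rational connection on the canonical bundle
of $X$, and is postcritically finite.
\end{itemize}
\end{theorem}

\pf We first obtain the invariant structure from Theorem \ref{cartan},
and then use its residues to control the critical orbits.

\step{1} Let $x$ be very general, and put $\hat\g=\varprojlim R_r(x)$.
Taking repeated total derivatives, as in Claim \ref{prolong}, shows that
$\hat\g$ consists exactly of the formal vector fields at $x$ annihilating
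all differential invariants. So it is a closed Lie algebra. It surjects
onto each $R_r(x)$, and in particular it is transitive. By Proposition
\ref{estimate} it does not contain all formal vector fields.

Let $\zeta$ be a point above $x$ in a bundle associated with some $F_r$,
and suppose that the isotropy algebra of $\hat\g$ fixes $\zeta$. By Lemma
\ref{orbit}, the closure of the orbit of $\zeta$ is an invariant
multisection of that bundle. If the linear isotropy is reducible, we
apply this to an invariant subspace and obtain (a).

Assume that the linear isotropy is irreducible. If $\hat\g$ is
finite-dimensional, then $f$ preserves a rational affine connection, by
Theorem \ref{equiv}, and hence a rational connection on the canonical
bundle. Otherwise, by Theorem \ref{cartan}, $\hat\g$ preserves a formal
volume form up to constant factors. It then preserves the connection on
the canonical bundle for which this form is parallel. Take for $\zeta$
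the value of that connection at $x$. We get an invariant multisection of
the affine bundle of connections, and its barycentre is an invariant
rational connection.

\step{2} In local coordinates, the form $\theta$ of an invariant
connection satisfies $\theta+d\log\operatorname{Jac}f=f^*\theta$. Let $D$
be a prime divisor along which $f$ has ramification index $e$. Suppose
that $\theta$ has at most a logarithmic pole along $f(D)$, with constant
residue. Then the same holds along $D$, and
\[
1-\operatorname{Res}_D\theta=e\,\big(1-\operatorname{Res}_{f(D)}\theta\big).
\]

Suppose that some $D$ with $e\geq2$ has an infinite forward orbit. The
connection has finitely many polar divisors, so it is regular along
$f^m(D)$ for some $m\geq1$. By the formula above,
$1-\operatorname{Res}\theta$ is an integer greater than $1$ along $D$ and
along all its iterated preimages. These divisors are all polar, hence
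finite in number. Therefore $f^{-j}(D)$ and $f^{-j'}(D)$ share a
component for some $j\neq j'$. This makes $D$ periodic, a contradiction.
\epf

\begin{remark}
Theorem \ref{hyper} gives a necessary condition only. Apart from the
integrable maps, we do not classify the endomorphisms in (a) and (b).
\end{remark}

\end{document}
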